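\documentclass[10pt, a4paper]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\title[Isoperimetric Exponent for Surfaces]{The Optimal Isoperimetric
Exponent for Surfaces in Carnot Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Primary: 20F65; Secondary: 20F18, 22E25, 49Q15, 19C20.}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{que}[equation]{Question}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sln}{\mathfrak{sl}_n}
\newcommand{\M}{\mathbf{M}}
\newcommand{\FV}{\operatorname{FV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\gen}[1]{\langle #1 \rangle}
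\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\T}{\mathsf{T}}
\renewcommand{\d}{\mathrm{d}}

\begin{document}

\begin{abstract}
We determine the {\em optimal isoperimetric exponent} for $2$-dimensional
cycles in {\em Carnot groups} of a given step. Wenger proved that in a Carnot
group of step $c$, with a left-invariant Riemannian metric, a $2$-cycle of area
$v \geq 1$ bounds a chain of volume $O(v^{c + 1/(c+1)})$. The jet groups show
that the exponent must be at least $1 + c/2$.

We prove that Wenger's bound is attained, for every $c \geq 2$, by the kernel
of $\SL_{12}(\R[t]/(t^{c+1})) \to \SL_{12}(\R)$. In particular, the optimal
exponent for {\em nilpotent groups of class $2$} is $7/3$.

The extremal cycles are long and thin, and they involve an unbounded number of
scales. Their construction uses the Steinberg relations and the Hall--Witt
identity. Their filling volume is detected by the Cartan $3$-form.
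\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\subsection{}
This paper is about the volume needed to fill a closed surface in a nilpotent
group.

Let $G$ be a simply connected nilpotent Lie group with a left-invariant
Riemannian metric. The {\em filling volume} $\FV(Z)$ of an integral $k$-cycle
$Z$ in $G$ is the infimum of the masses $\M(W)$ of integral chains $W$ with
$\partial W = Z$. The {\em filling function} is
\[ \FV^{k+1}_G(v) := \sup\, \{ \FV(Z) \mid Z \text{ is a $k$-cycle and }
\M(Z) \leq v \} . \]
We write $f \lesssim f'$ if $f(v) \leq C f'(v)$ for some constant $C$ and all
large $v$, and $f \asymp f'$ if also $f' \lesssim f$. The growth of the filling
function does not depend on the metric. The homological filling functions of a
finitely generated nilpotent group grow like those of its real Malcev
completion; see \cite[Section 2]{Yo1} and \cite{Pa}.

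For $k = 1$ the worst case is known. Gersten, Holt and Riley \cite{GHR} proved
that in a finitely generated nilpotent group of class $c$, loops of length $v$
have filling area $O(v^{c+1})$. The free nilpotent groups attain this bound
\cite{BMS}.

\subsection{}
Now take $k = 2$. Recall that $G$ is a {\em Carnot group of step $c$} if its
Lie algebra has a grading $\g = V_1 \oplus \cdots \oplus V_c$, with
$V_c \neq 0$, such that $V_1$ generates $\g$. The following bound is the case
$k = 2$ of the results in \cite[Sections 7--8]{We}.

\begin{thm}[Wenger] \label{thm:upper}
If $G$ is a Carnot group of step $c$, then
\[ \FV^3_G(v) \lesssim v^{\, c + \frac{1}{c+1}} . \]
\end{thm}

In the other direction, Young \cite[Theorem 1]{Yo1} showed that the jet group
$J^{c-1}(\R^2)$, which has step $c$, satisfies $\FV^3(v) \asymp v^{1 + c/2}$.
We have found no larger exponent in the literature. The two exponents agree
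only when $c = 1$. For $c = 2$ they are $2$ and $7/3$, and for large $c$ one is
nearly twice the other.

\subsection{}
We close this gap. Fix an integer $n \geq 12$. The {\em truncated current
group} of step $c$ is
\begin{equation} \label{eqn:Gc}
G_c := \operatorname{Ker} \bigl( \SL_n(\R[t]/(t^{c+1})) \to \SL_n(\R) \bigr) ,
\end{equation}
where the map sends $t$ to $0$. It is a Carnot group of step $c$. Its elements
with integer coefficients form a cocompact lattice $\Gamma_c$.

\begin{thm}[The Optimal Exponent] \label{thm:main}
For every $c \geq 2$ one has
\[ \FV^3_{G_c}(v) \asymp v^{\, c + \frac{1}{c+1}} . \]
Thus the exponent in Theorem \textup{\ref{thm:upper}} cannot be lowered for any
$c$, even among Carnot groups that have lattices.
\end{thm}

(The case $c = 1$ of the last sentence is settled by $\R^3$.) A nilpotent Lie
algebra of class $2$ always has a Carnot grading: take $V_2 := [\g, \g]$, and
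let $V_1$ be any complement. So in class $2$ no grading hypothesis is needed.

\begin{cor}[Class Two]
Every finitely generated nilpotent group of class $2$ satisfies
$\FV^3(v) \lesssim v^{7/3}$. The group $\Gamma_2$ satisfies
$\FV^3(v) \asymp v^{7/3}$.
\end{cor}

\subsection{}
Here is how the extremal cycles are made. Lower bounds for filling functions of
Carnot groups are usually obtained by dilating one fixed cycle. That method
cannot give an exponent above $1 + c/2$; see Remark \ref{rem:dilate}. We use
two independent scales, $\rho \leq \tau$.

Take a horizontal loop of length about $\rho$, spanned by a {\em cap} of area
about $\rho^{c+1}$. Put the loop and its reverse at two points that differ by a
central element of size $\tau^c$. These points are at distance about $\tau$. We
call the resulting $1$-cycle a {\em dipole}. Suppose a suitable sum of dipoles
bounds a horizontal surface. Closing this surface with the caps gives a
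$2$-cycle, and a closed left-invariant $3$-form shows that its filling volume
is at least of order $\tau^c \rho^{c+1}$. The form is studied in Section
\ref{sec:form}.

The difficulty is to make the area of the horizontal surface as small as
$O(\tau \rho)$, which is the area of a tube of length $\tau$ and width $\rho$.
Once this is done we take $\tau = \rho^c$. The area of the cycle is then
$O(\rho^{c+1})$, and its filling volume is at least of order
$\rho^{c^2 + c + 1}$.

\subsection{}
In Section \ref{sec:words} we prove that all Steinberg relations over $t \Z[t]$
are realized by horizontal surfaces. Two consequences are drawn in Section
\ref{sec:dipoles}.

The first is the {\em Core Theorem} \ref{thm:core}: when $\tau = \rho$, a
certain sum of dipoles bounds a horizontal surface. The second is the {\em
Exchange Theorem} \ref{thm:exchange}: one can multiply $\tau$ by $2^{c+1}$ and
divide $\rho$ by $2^c$ by attaching a horizontal surface of area
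$O(\tau \rho)$. The attached surface is a network of tubes, each running in
directions that commute with its cross-section.

An exchange preserves $\tau^c \rho^{c+1}$ and doubles $\tau \rho$. So when it
is repeated, the areas form a geometric series, dominated by its last term. The
summation is carried out in Section \ref{sec:cycles}. To keep the paper
self-contained, we begin in Section \ref{sec:chains} with Wenger's proof of
Theorem \ref{thm:upper}.

\subsection{}
Finally we discuss earlier work. The study of higher filling functions of
nilpotent groups goes back to Gromov \cite[Section 5]{Gr}. Exact computations
for particular families are due to Young \cite{Yo1, Yo2} and Gruber \cite{Gb}.
The recent paper of Pallier \cite{Pa} proves polynomial bounds for all finitely
generated nilpotent groups. Its account of the subject lists optimal general
bounds only for loops and in the top dimension.

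Several of our tools are known. Lower bounds by means of invariant forms appear
in \cite{Bu, Yo1}. Our $3$-form comes from the trace form, and belongs to the
cohomology of truncated current algebras studied in \cite{FGT}. Invariant
symmetric forms also govern the Dehn functions of certain solvable groups
\cite{CT}. Horizontal fillings of relators, and their dilations, are used in
\cite{Yo1}. Step 2 in the proof of Theorem \ref{thm:steinberg} is the mechanism
behind the quadratic Dehn function of the $5$-dimensional Heisenberg group
\cite{Al, Yo1}. Deriving Steinberg relations with the help of a spare index is
a classical technique; cf.\ \cite[Section 5]{Mi} and \cite{KM}. The calculation
in Subsection \ref{subsec:core} is modeled on the calculus of Dennis--Stein
symbols \cite{DS}. To the best of our knowledge, the Exchange Theorem and the
cycles obtained by iterating it are new.


\section{Chains in Carnot Groups} \label{sec:chains}

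\subsection{Conventions}
In this section $G$ is any Carnot group of step $c$. It carries a
left-invariant Riemannian metric for which the subspaces $V_s$ are orthogonal.
Elements of $V_s$ are said to have {\em weight} $s$. The closed ball with
center $p$ and radius $r$ is $B(p, r)$.

A {\em chain} is a compactly supported integral current \cite{Fe}. The group
ring $\Z[G]$ acts on chains by left translation. Throughout the paper, $C$
stands for a positive constant that depends only on the group and on choices
made once and for all. Its value may change from line to line.

The {\em dilation} $\delta_\lambda$ is the endomorphism of $G$ that acts on
$V_s$ as multiplication by $\lambda^s$. For $0 \leq \lambda \leq 1$ it is
$\lambda$-Lipschitz.

\begin{dfn}
A Lipschitz map to $G$ is {\em horizontal} if its differential takes values,
almost everywhere, in the left-invariant distribution defined by $V_1$. A {\em
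horizontal $2$-chain} is a finite integer combination of images of triangles
under horizontal maps.
\end{dfn}

Translates and dilates of a horizontal $2$-chain $H$ are horizontal, and
\begin{equation} \label{eqn:scale}
\M(\delta_\lambda H) = \lambda^2 \cdot \M(H) .
\end{equation}

The {\em Euler field} is
$E(g) := \frac{\d}{\d \lambda} \big|_{\lambda = 1} \delta_\lambda(g)$. Let
$\bar{E}(g) \in \g$ be the left translate of $E(g)$ to the identity. Since
dilations are homomorphisms,
\begin{equation} \label{eqn:euler}
\bar{E}(g h) = \operatorname{Ad}(h^{-1}) \bar{E}(g) + \bar{E}(h) .
\end{equation}

\subsection{Cones}

\begin{lem} \label{lem:cone}
A cycle $Z$ of dimension $1$ or $2$, supported in $B(p, r)$, bounds a chain
supported in $B(p, r)$ of mass at most $C (r + r^c) \cdot \M(Z)$.
\end{lem}

\begin{proof}
We can assume $p = 1$. Consider a unit speed path starting at $1$, with
left-trivialized velocity $\xi = \sum_s \xi_s$, $\xi_s \in V_s$. By
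(\ref{eqn:euler}), the derivative of $\bar{E}$ along the path is
$\sum_s s \xi_s - [\xi, \bar{E}]$. The weight $s$ component of
$[\xi, \bar{E}]$ involves only components of $\bar{E}$ of weight less than $s$.
Induction on $s$ gives $|E| \leq C (r + r^c)$ on $B(1, r)$.

Now use the homotopy $(\lambda, g) \mapsto \delta_\lambda(g)$,
$0 \leq \lambda \leq 1$. It stays in $B(1, r)$ and is $1$-Lipschitz in $g$. Its
velocity in $\lambda$ is $\lambda^{-1} (\delta_\lambda)_* E(g)$, which has norm
at most $|E(g)|$. The image of $[0,1] \times Z$ is the required chain.
\end{proof}

\begin{rem} \label{rem:dilate}
Fix a nonzero $2$-cycle $Z$, and let $\lambda \to \infty$. The support of
$\delta_\lambda Z$ has diameter $O(\lambda)$, and
$\M(\delta_\lambda Z) \geq \lambda^2 \M(Z)$. By the lemma,
$\FV(\delta_\lambda Z) = O \bigl( \M(\delta_\lambda Z)^{1 + c/2} \bigr)$.
\end{rem}

\begin{lem} \label{lem:loops}
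A $1$-cycle of mass $\ell$ bounds a chain of mass at most
$C (\ell^2 + \ell^{c+1})$, supported within distance $\ell$ of the cycle.
\end{lem}

\begin{proof}
The cycle is a countable sum of closed curves whose lengths add up to $\ell$;
see \cite[4.2.25]{Fe}. Apply Lemma \ref{lem:cone} to each curve, taking $p$ on
that curve.
\end{proof}

\subsection{The Upper Bound}
The argument in this subsection is Wenger's.

\begin{proof}[Proof of Theorem \textup{\ref{thm:upper}}]
Let $v \geq 1$, and let $Z$ be a $2$-cycle with $\M(Z) \leq v$. Put
$F(r) := \min(r^2, r^{1 + 1/c})$, and let $m(x, r)$ be the mass of $Z$ in
$B(x, r)$. For a constant $0 < \epsilon \leq 1/4$, to be chosen below, define
\[ r_x := \sup\, \{ r \geq 0 \mid m(x, r) \geq \epsilon F(r) \} . \]
The density of $Z$ is at least $1$ almost everywhere with respect to its mass
measure, and $r_x > 0$ at such points. We have
\begin{equation} \label{eqn:rx}
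m(x, r_x) \geq \epsilon F(r_x) , \qquad
m(x, \lambda r_x) \leq \lambda^2 \epsilon F(r_x) \ \text{ for } \lambda > 1 .
\end{equation}
In particular $r_x \leq C v^{c/(c+1)}$.

By slicing, there is a radius between $r_x$ and $2 r_x$ such that the
restriction $Z_x$ of $Z$ to the ball of this radius about $x$ is a chain, and
\[ \ell := \M(\partial Z_x) \leq 4 \epsilon F(r_x) / r_x \leq r_x . \]
Both $(F(r)/r)^2$ and $(F(r)/r)^{c+1}$ are at most $F(r)$. So Lemma
\ref{lem:loops} gives a chain $U_x$ in $B(x, 3 r_x)$ with
$\partial U_x = \partial Z_x$ and $\M(U_x) \leq C \epsilon^2 F(r_x)$. Choose
$\epsilon$, depending only on $G$, so that this forces
$\M(U_x) \leq \frac{1}{2} \M(Z_x)$.

By the $5r$-covering lemma and (\ref{eqn:rx}), there is a finite set $X$ such
that the balls $B(x, 2 r_x)$, $x \in X$, are disjoint, and
$\sum_{x \in X} \M(Z_x) \geq \M(Z)/200$. The cycle
\[ Z' := Z - \sum\nolimits_{x \in X} (Z_x - U_x) \]
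has mass at most $(1 - \frac{1}{400}) \M(Z)$. Applying Lemma \ref{lem:cone} to
the cycles $Z_x - U_x$, we fill $Z - Z'$ by a chain of mass at most
$C v^{c^2/(c+1)} \M(Z)$.

Repeat this with $Z'$ in place of $Z$, and so on. The masses decay
geometrically, and by (\ref{eqn:rx}) so do the bounds on the radii. Hence the
sum of the fillings converges in mass to a compactly supported chain with
boundary $Z$. Its mass is at most $C v^{1 + c^2/(c+1)}$, and
$1 + \frac{c^2}{c+1} = c + \frac{1}{c+1}$.
\end{proof}


\section{The Cartan Form on a Truncated Current Group} \label{sec:form}

For the rest of the paper $c \geq 2$, the group $G := G_c$ is the one in
(\ref{eqn:Gc}), and
\[ w := 2c + 1 . \]

\subsection{The Form and its Primitive}
The Lie algebra of $G$ is $\g = \bigoplus_{s=1}^c V_s$, where
$V_s = \sln(\R) \cdot t^s$. It is generated by $V_1$ because $\sln(\R)$ is
perfect. We view $\g$ as a linear subspace of $\sln(\R[t])$. In this section
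$[A, B]$ means the bracket of $\sln(\R[t])$. The bracket of $\g$ is its
truncation $[A, B]_{\leq c}$.

Let $\beta(A, B)$ be the coefficient of $t^w$ in $\tr(A B)$. This is an
invariant symmetric bilinear form on $\sln(\R[t])$.

\begin{dfn}
The {\em Cartan form} is the left-invariant $3$-form $\omega$ on $G$ given by
\[ \omega(A_1, A_2, A_3) := \beta(A_1, [A_2, A_3]) , \qquad A_i \in \g . \]
We let $\alpha := \frac{1}{w} \iota_E \omega$, which is a $2$-form on $G$.
\end{dfn}

\begin{prop} \label{prop:cartan}
One has $\d \alpha = \omega$. The integral of $\alpha$ on any horizontal
$2$-chain is zero.
\end{prop}

\begin{proof}
We first show that $\omega$ is closed. Take homogeneous elements
$A_0, \ldots, A_3 \in \g$. Then
\[ \d \omega(A_0, \ldots, A_3) = \sum\nolimits_{i < j} (-1)^{i+j} \,
\beta \bigl( [A_i, A_j]_{\leq c}, [A_k, A_l] \bigr) , \]
where $k < l$ are the two remaining indices. All terms vanish unless the four
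weights add up to $2c + 1$. In that case exactly one of two complementary pairs
has total weight at most $c$, and complementary pairs carry the same sign. So
the sum is
\[ - \beta([A_0, A_1], [A_2, A_3]) + \beta([A_0, A_2], [A_1, A_3])
- \beta([A_0, A_3], [A_1, A_2]) . \]
This is zero, by the invariance of $\beta$ and the Jacobi identity.

Since $\delta_\lambda^* \omega = \lambda^w \omega$, the Lie derivative of
$\omega$ along $E$ is $w \omega$. Cartan's formula gives $\d \alpha = \omega$.

Finally, if $A, B \in V_1$ and $X \in V_s$, then $\omega(X, A, B) = 0$, because
$s + 2 \leq c + 2 < w$. (Here we use $c \geq 2$.) Hence $\alpha$ vanishes on
pairs of horizontal vectors.
\end{proof}

\subsection{Integration on Caps}
For $A, B \in \g$ let $\kappa(A, B) \in \sln(\R)$ be the coefficient of
$t^{c+1}$ in $[A, B]$. Thus $\kappa$ is a matrix valued left-invariant $2$-form
on $G$.

\begin{lem} \label{lem:flux}
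Let $X \in \sln(\R)$ and $z := 1 + X t^c \in G$. For any $2$-chain $\Delta$,
\[ \int_{(z - z^{-1}) \cdot \Delta} \alpha =
\frac{2c}{w} \cdot \tr \Bigl( X \cdot \int_\Delta \kappa \Bigr) . \]
\end{lem}

\begin{proof}
The element $z = \exp(X t^c)$ is central, and $\bar{E}(z) = c X t^c$. By
(\ref{eqn:euler}) we get $\bar{E}(z^{\pm 1} g) = \bar{E}(g) \pm c X t^c$. So
the pullback of $\alpha$ by left translation by $z^{\pm 1}$ is
$\alpha \pm \frac{c}{w} \iota_{X t^c} \omega$. By definition,
$\iota_{X t^c} \omega = \tr(X \kappa)$.
\end{proof}

\begin{lem} \label{lem:charge}
Let $\gamma$ be a horizontal path in $G_{c+1}$ from $1$ to $1 + q t^{c+1}$,
where $q \in \sln(\R)$. Let $Y$ be its projection to $G$, which is a closed
path. If $\partial \Delta = Y$, then $\int_\Delta \kappa = q$.
\end{lem}

\begin{proof}
Let $p : G_{c+1} \to G$ be the projection, and let $\theta$ be the coefficient
of $t^{c+1}$ in the form $g^{-1} \d g$ on $G_{c+1}$. The Maurer--Cartan
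equation says that $\d \theta = - p^* \kappa$. Hence $\kappa$ is closed. As $G$
is contractible, it suffices to treat one chain $\Delta$.

Close up $\gamma$ by the segment $s \mapsto 1 + (1 - s) q t^{c+1}$,
$0 \leq s \leq 1$, and fill the resulting loop by a chain $\Delta'$ in
$G_{c+1}$. The form $\theta$ vanishes along $\gamma$, and its integral on the
segment is $-q$. The chain $\Delta := p_* \Delta'$ has boundary $Y$, and
$\int_\Delta \kappa = - \int_{\Delta'} \d \theta = q$.
\end{proof}


\section{Horizontal Words} \label{sec:words}

\subsection{The Group of Words}
The commutator of two group elements is written
$(x, y) := x y x^{-1} y^{-1}$. We shall use the identities
\begin{equation} \label{eqn:comm}
(x y, z) = x (y, z) x^{-1} \cdot (x, z) , \qquad
(x, y z) = (x, y) \cdot y (x, z) y^{-1} .
\end{equation}
They imply the following fact. Suppose two subgroups are given by generators,
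and the commutator of any generator of the first with any generator of the
second centralizes both subgroups. Then the commutator pairing between the two
subgroups is {\em bimultiplicative}.

\begin{dfn}
Let $P$ be the group with a generator $\gen{A}$ for every $A \in \sln(\Z)$, and
a relation $\gen{A} \gen{B} = \gen{A + B}$ whenever $A B = B A$.
\end{dfn}

A {\em word} is a finite sequence $(A_1, \ldots, A_m)$ in $\sln(\Z)$. Its terms
are its {\em letters}. It represents the element $\gen{A_1} \cdots \gen{A_m}$.
Since $\gen{A}^{-1} = \gen{-A}$, every element of $P$ is represented by a word.
The {\em path} of the word is the horizontal path in $G$, starting at $1$,
whose $l$-th piece is
\[ s \mapsto \exp(t A_1) \cdots \exp(t A_{l-1}) \cdot \exp(s t A_l) ,
\qquad 0 \leq s \leq 1 . \]

Let $\mathcal{C}$ be the $\Z[G]$-module of $1$-chains in $G$, modulo boundaries
of horizontal $2$-chains. If $A B = B A$, then the map $X \mapsto \exp(t X)$ is
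horizontal on the triangle with vertices $0$, $A$, $A + B$. Therefore the
endpoint of the path of a word, and the class of this path in $\mathcal{C}$,
depend only on the element of $P$ that the word represents. We obtain a
homomorphism $\pi : P \to G$ and a function $\phi : P \to \mathcal{C}$, with
\[ \phi(x y) = \phi(x) + \pi(x) \cdot \phi(y) . \]
Let $K := \operatorname{Ker}(\pi)$. The restriction of $\phi$ to $K$ is a
homomorphism, so it vanishes on the commutator subgroup $(K, K)$. Moreover
\begin{equation} \label{eqn:conj}
\phi(x y x^{-1}) = \pi(x) \cdot \phi(y) \quad \text{for } x \in P, \ y \in K .
\end{equation}

\subsection{Steinberg Relations}
We denote by $e_1, \ldots, e_n$ the standard column vectors, and by
$e_{ij} := e_i e_j^\T$ the matrix units.

\begin{thm} \label{thm:steinberg}
There are elements $x_{ij}(f) \in P$, for $i \neq j$ and $f \in t \Z[t]$, with
$x_{ij}(t) = \gen{e_{ij}}$, satisfying these relations:
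\begin{enumerate}
\item[(i)] $x_{ij}(f) \cdot x_{ij}(f') = x_{ij}(f + f')$.
\item[(ii)] $(x_{ij}(f), x_{kl}(f')) = 1$ if $j \neq k$ and $i \neq l$.
\item[(iii)] $(x_{ij}(f), x_{jk}(f')) = x_{ik}(f f')$ if $i, j, k$ are distinct.
\end{enumerate}
\end{thm}

\begin{proof}
We first construct the elements $x_{ij,s} = x_{ij}(t^s)$. Call a family
$\{ x_{ij,s} \}_{1 \leq s \leq N}$ {\em admissible} if
$x_{ij,1} = \gen{e_{ij}}$, and
\[ (x_{ij,s}, x_{jk,s'}) = x_{ik,s+s'} \]
whenever $i, j, k$ are distinct and $s + s' \leq N$.

\medskip \noindent
Step 1. We claim that in an admissible family, $x_{ij,s}$ commutes with
$x_{kl,s'}$ for all $s, s' \leq N$, provided $j \neq k$ and $i \neq l$. Use
induction on $s + s'$. For $s = s' = 1$ the claim holds because the matrices
$e_{ij}$ and $e_{kl}$ commute. Otherwise we can assume $s \geq 2$. Choose
$a \notin \{ i, j, k, l \}$. Then $x_{ij,s} = (x_{ia,1}, x_{aj,s-1})$, and by
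induction both entries commute with $x_{kl,s'}$.

\medskip \noindent
Step 2. We construct an admissible family with $N = 2$. Let $i, k, a, b$ be
distinct. The matrices $e_{ia} + e_{ib}$ and $e_{ak} - e_{bk}$ have product
zero in both orders. Hence $\gen{e_{ia}} \gen{e_{ib}}$ commutes with
$\gen{e_{ak}} \gen{e_{bk}}^{-1}$. The two generators involving $a$ commute with
the two involving $b$, so
\[ \bigl( \gen{e_{ia}}, \gen{e_{ak}} \bigr) \cdot
\bigl( \gen{e_{ib}}, \gen{e_{bk}}^{-1} \bigr) = 1 . \]
Given two values of $a$, we can use the same $b$ for both. So the first factor
is independent of $a \notin \{ i, k \}$, and we call it $x_{ik,2}$.

\medskip \noindent
Step 3. We extend an admissible family from $N \geq 2$ to $N + 1$. Fix
$i \neq k$. It must be shown that
\[ y(a, s) := (x_{ia,s}, x_{ak,N+1-s}) \]
is independent of $a \notin \{ i, k \}$ and of $s \in \{ 1, \ldots, N \}$; this
element will be $x_{ik,N+1}$. Take distinct $a, b \notin \{ i, k \}$, take
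$s < s'$, and put
\[ \xi := x_{ia,s} , \quad \eta := x_{ab,s'-s} , \quad
\zeta := x_{bk,N+1-s'} , \]
\[ \mu := (\xi, \eta) = x_{ib,s'} , \qquad
\nu := (\eta, \zeta) = x_{ak,N+1-s} . \]
By Step 1, $\xi$ commutes with $\zeta$, and $\nu$ commutes with both $\mu$ and
$\zeta$. Using (\ref{eqn:comm}) we get
\[ \xi \nu \xi^{-1} = (\mu \eta, \zeta) = \mu \nu \mu^{-1} (\mu, \zeta)
= (\mu, \zeta) \cdot \nu . \]
This says that $y(a, s) = y(b, s')$. So the two elements agree whenever
$a \neq b$ and $s \neq s'$. There are at least three values of $a$ and at least
two values of $s$. It follows that $y(a, s)$ is independent of $a$, and then
that it is independent of $s$.

\medskip \noindent
Step 4. For $f = \sum_s m_s t^s$ define $x_{ij}(f) := \prod_s x_{ij,s}^{m_s}$.
Relations (i) and (ii) follow from Step 1. Relation (iii) follows by
bimultiplicativity.
\end{proof}

By (iii) and induction on the degree, $\pi(x_{ij}(f)) = 1 + f e_{ij}$. The
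group $P$ does not depend on $c$, so this formula is valid in $G_{c+1}$ too.

\begin{dfn} \label{dfn:Y}
For all $i \neq j$ fix a word representing $x_{ij}(t^{c+1}) \in K$. Its path is
a horizontal $1$-cycle in $G$, which we denote by $Y_{ij}$.
\end{dfn}

\begin{lem} \label{lem:dilY}
Let $m$ be a positive integer. Then $\delta_m Y_{ij} - m^{c+1} Y_{ij}$ bounds a
horizontal $2$-chain.
\end{lem}

\begin{proof}
Multiplying the letters of a word by $m$ applies $\delta_m$ to its path. This
operation defines an endomorphism of $P$ that sends $x_{ij}(t)$ to
$x_{ij}(m t)$. By (iii) it sends $x_{ij}(t^s)$ to $x_{ij}(m^s t^s)$ for all
$s$. Now take $s = c + 1$ and apply $\phi$.
\end{proof}

\begin{lem} \label{lem:cap}
For every $\rho \geq 1$ there is a $2$-chain $\Delta_{ij}(\rho)$ such that
\[ \partial \Delta_{ij}(\rho) = \delta_\rho Y_{ij} , \qquad
\M(\Delta_{ij}(\rho)) \leq C \rho^{c+1} , \qquad
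\int_{\Delta_{ij}(\rho)} \kappa = \rho^{c+1} e_{ij} . \]
\end{lem}

\begin{proof}
The closed path $\delta_\rho Y_{ij}$ has length at most $C \rho$, so Lemma
\ref{lem:loops} provides a filling of the stated mass. The path of the same
word in $G_{c+1}$, dilated by $\rho$, ends at $1 + \rho^{c+1} e_{ij} t^{c+1}$.
Lemma \ref{lem:charge} gives the integral.
\end{proof}

\subsection{Words for Matrices of Rank One}
For a set of indices $I$, let $\Z^I \subset \Z^n$ be the span of the vectors
$e_p$, $p \in I$.

\begin{lem} \label{lem:rankone}
Let $I$, $J$ and $\{ a, a' \}$ be disjoint sets of indices, with $a \neq a'$.
Let $\bu \in \Z^I$, $\bv \in \Z^J$ and $s \geq 2$. Then the element
\[ \prod\nolimits_{p \in I, \, r \in J} \, x_{pr}(\bu_p \bv_r t^s) \in P \]
is represented by a word whose letters, up to sign, are among
\[ \bu e_a^\T , \quad e_{a a'} , \quad e_{a' a} , \quad
e_a \bv^\T , \quad e_{a'} \bv^\T . \]
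\end{lem}

\begin{proof}
Put $y_a(m) := \prod_{r \in J} x_{ar}(\bv_r t^m)$, and define $y_{a'}(m)$ in
the same way. Then $y_a(1) = \gen{e_a \bv^\T}$. Theorem \ref{thm:steinberg} and
bimultiplicativity give
\[ y_a(m + 1) = \bigl( \gen{e_{a a'}}, y_{a'}(m) \bigr) . \]
The same formulas hold with $a$ and $a'$ interchanged. So all these elements
are represented by words in the allowed letters. Since
$\gen{\bu e_a^\T} = \prod_{p \in I} x_{pa}(\bu_p t)$, the element in the
statement is $\bigl( \gen{\bu e_a^\T}, y_a(s - 1) \bigr)$, again by
bimultiplicativity.
\end{proof}


\section{Dipoles} \label{sec:dipoles}

\subsection{The Core} \label{subsec:core}
For $i \neq j$ let $z_{ij} := 1 + e_{ij} t^c$, a central element of $G$.

\begin{dfn}
For $\tau, \rho > 0$ the {\em dipole cycle} is the $1$-cycle
\[ D(\tau, \rho) := w \cdot \sum_{\substack{1 \leq i, j \leq 3 \\ i \neq j}}
\bigl( \delta_\tau(z_{ij}) - \delta_\tau(z_{ij})^{-1} \bigr) \cdot
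\delta_\rho Y_{ji} . \]
The differences are taken in the group ring $\Z[G]$.
\end{dfn}

\begin{thm}[Core Theorem] \label{thm:core}
There is a horizontal $2$-chain $H_0$ such that $\partial H_0 = D(1, 1)$.
\end{thm}

The proof comes after two lemmas. We calculate in the group
$\bar{P} := P / (K, K)$. If $t^{w+1}$ divides $f$, then $f$ is a product of two
multiples of $t^{c+1}$. So relation (iii) of Theorem \ref{thm:steinberg} shows
that
\begin{equation} \label{eqn:deep}
x_{ij}(f) = 1 \ \text{ in } \bar{P} \quad \text{if } t^{w+1} \mid f .
\end{equation}

For $i \neq j$ and $1 \leq s \leq w - 1$ define
\[ h_{ij}(s) := \bigl( x_{ij}(t^s), x_{ji}(t^{w-s}) \bigr) . \]
One of $s$ and $w - s$ exceeds $c$, so $h_{ij}(s) \in K$. Let
$d_{ij}(s) := \phi(h_{ij}(s)) \in \mathcal{C}$. By definition
\begin{equation} \label{eqn:skew}
d_{ji}(w - s) = - d_{ij}(s) .
\end{equation}

\begin{lem} \label{lem:central}
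Let $i, j, k$ be distinct, and let $f \in t \Z[t]$. In $\bar{P}$, the element
$h_{ij}(s)$ commutes with $x_{ik}(f)$, $x_{jk}(f)$, $x_{ki}(f)$ and
$x_{kj}(f)$.
\end{lem}

\begin{proof}
The function $(f, f') \mapsto x_{ik}(f) x_{jk}(f')$ is a homomorphism
$(t \Z[t])^2 \to P$. By the Steinberg relations, conjugation by $x_{ij}(t^s)$
and by $x_{ji}(t^{w-s})$ corresponds to the action on $(t \Z[t])^2$ of the
matrices
\[ \begin{pmatrix} 1 & t^s \\ 0 & 1 \end{pmatrix} \quad \text{and} \quad
\begin{pmatrix} 1 & 0 \\ t^{w-s} & 1 \end{pmatrix} . \]
These two matrices commute modulo $t^w$. So conjugation by $h_{ij}(s)$ changes
$f$ and $f'$ by multiples of $t^{w+1}$, and (\ref{eqn:deep}) applies. For the
products $x_{ki}(f) x_{kj}(f')$ the argument is the same, with the inverse
transposes of these matrices.
\end{proof}

\begin{lem} \label{lem:cocycle}
Let $i, j, k$ be distinct, and let $s_1, s_2 \geq 1$ with $s_1 + s_2 < w$. Then
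\[ d_{ik}(s_1 + s_2) = d_{ij}(s_1) + d_{jk}(s_2) . \]
\end{lem}

\begin{proof}
Put $s_3 := w - s_1 - s_2$, and
\[ \xi := x_{ij}(t^{s_1}) , \quad \eta := x_{jk}(t^{s_2}) , \quad
\zeta := x_{ki}(t^{s_3}) . \]
The Hall--Witt identity, valid in any group, reads
\[ \bigl( (\xi, \eta), \eta \zeta \eta^{-1} \bigr) \cdot
\bigl( (\eta, \zeta), \zeta \xi \zeta^{-1} \bigr) \cdot
\bigl( (\zeta, \xi), \xi \eta \xi^{-1} \bigr) = 1 . \]
Write $\mu := (\xi, \eta) = x_{ik}(t^{s_1 + s_2})$ and
$\nu := (\eta, \zeta) = x_{ji}(t^{s_2 + s_3})$. By (\ref{eqn:comm}) the first
factor is
\[ (\mu, \nu \zeta) = (\mu, \nu) \cdot \nu (\mu, \zeta) \nu^{-1}
= x_{jk}(- t^{w + s_2}) \cdot \nu \, h_{ik}(w - s_3) \, \nu^{-1} . \]
By (\ref{eqn:deep}) and Lemma \ref{lem:central}, this equals $h_{ik}(w - s_3)$
in $\bar{P}$. The other two factors are obtained by cyclic permutation. Applying
$\phi$ gives
\[ d_{ik}(w - s_3) + d_{ji}(w - s_1) + d_{kj}(w - s_2) = 0 . \]
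Now use (\ref{eqn:skew}).
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:core}}]
Let $S(s)$ be the sum of the classes $d_{ij}(s)$ over the six ordered pairs of
distinct indices in $\{ 1, 2, 3 \}$. Summing the equation in Lemma
\ref{lem:cocycle} over the six orderings of $\{ 1, 2, 3 \}$, we get
$S(s_1 + s_2) = S(s_1) + S(s_2)$. So $S(s) = s \cdot S(1)$ for
$1 \leq s \leq w - 1$. On the other hand $S(w - 1) = - S(1)$ by
(\ref{eqn:skew}). Hence $w \cdot S(1) = 0$, and therefore $w \cdot S(c) = 0$.

By (\ref{eqn:conj}), $d_{ij}(c)$ is the class of $(z_{ij} - 1) \cdot Y_{ji}$.
Since $c \geq 2$, for a third index $k$ we can write
$d_{ij}(c) = d_{ik}(1) + d_{kj}(c - 1)$. By Lemma \ref{lem:central} and
(\ref{eqn:conj}), both summands are fixed by $z_{ij} = \pi(x_{ij}(t^c))$. So
the class of $(z_{ij} - z_{ij}^{-1}) \cdot Y_{ji}$ is
\[ (1 + z_{ij}^{-1}) \cdot d_{ij}(c) = 2 d_{ij}(c) . \]
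Thus the class of $D(1,1)$ in $\mathcal{C}$ is $2 w \cdot S(c) = 0$.
\end{proof}

\subsection{Thin Tubes} \label{subsec:tubes}
Fix distinct $i, j \in \{ 1, 2, 3 \}$. Because $n \geq 12$, we can choose
disjoint sets of indices
\[ I = \{ i, i_1, i_2, i_3 \} , \quad J = \{ j, j_1, j_2, j_3 \} , \quad
\{ a, a', b, b' \} , \]
each having four elements. For $\bu \in \Z^I$ and $\bv \in \Z^J$ put
\[ z(\bu, \bv) := 1 + \bu \bv^\T t^c . \]
These elements generate a central subgroup $\Lambda \subset G$, which contains
$z_{ij}$. Let $Q$ be the free abelian group of matrices with basis $e_{rp}$,
$r \in J$, $p \in I$. We extend Definition \ref{dfn:Y} linearly, by setting
$Y(q) := \sum q_{rp} Y_{rp}$ for $q \in Q$.

For $\tau, \rho > 0$ define a homomorphism $\Theta_{\tau, \rho}$ from
$\Z[\Lambda] \otimes Q$ to the group of $1$-cycles by
\[ \Theta_{\tau, \rho}(z \otimes q) := \delta_\tau(z) \cdot \delta_\rho Y(q) ,
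\qquad z \in \Lambda , \ q \in Q . \]

\begin{dfn}
An element $\chi \in \Z[\Lambda] \otimes Q$ is {\em thin} if there is a
constant $C_\chi$ such that, for all $\tau, \rho > 0$, the cycle
$\Theta_{\tau, \rho}(\chi)$ bounds a horizontal $2$-chain of mass at most
$C_\chi (\tau \rho + \rho^2)$.
\end{dfn}

Left translations preserve mass and horizontality. So the thin elements form a
$\Z[\Lambda]$-submodule.

\begin{lem} \label{lem:tube}
Let $\bu, \bu' \in \Z^I$ and $\bv, \bv' \in \Z^J$ satisfy
$\bu^\T \bu' = \bv^\T \bv' = 0$. Put $z := z(\bu, \bv)$ and
$q := \bv' (\bu')^\T$. Then $(z - 1) \otimes q$ is thin.
\end{lem}

\begin{proof}
Lemma \ref{lem:rankone}, with $s = c$, gives a word whose path $\sigma$ runs
from $1$ to $z$. Up to sign its letters are among
\[ \bu e_a^\T , \quad e_{a a'} , \quad e_{a' a} , \quad
e_a \bv^\T , \quad e_{a'} \bv^\T . \]
The same lemma, with $s = c + 1$ and with $I$ and $J$ interchanged, gives a
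word representing $\prod x_{rp}(q_{rp} t^{c+1})$. Up to sign its letters are
among
\[ \bv' e_b^\T , \quad e_{b b'} , \quad e_{b' b} , \quad
e_b (\bu')^\T , \quad e_{b'} (\bu')^\T . \]
The path $\gamma$ of this second word is closed, and it has the same class in
$\mathcal{C}$ as $Y(q)$. Fix a horizontal $2$-chain $H$ with
$\partial H = Y(q) - \gamma$.

A matrix from the first list and a matrix from the second list have product
zero in both orders. Indeed, in each product the inner pair of vectors either
has disjoint supports, or is one of the two pairs assumed to be orthogonal.
Consider the map
\[ (s, s') \mapsto \delta_\tau(\sigma(s)) \cdot \delta_\rho(\gamma(s')) , \]
defined on a fixed rectangle. Since the letters of the two words commute, its
left-trivialized partial derivatives are $\tau t A$ and $\rho t B$, where $A$
and $B$ are the letters being traversed. So it defines a horizontal $2$-chain
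$U$ of mass at most a constant times $\tau \rho$. Two sides of the rectangle
cancel, because $\gamma$ is closed. With the appropriate orientation,
$\partial U = (\delta_\tau(z) - 1) \cdot \delta_\rho \gamma$.

The horizontal chain $U + (\delta_\tau(z) - 1) \cdot \delta_\rho H$ has
boundary $\Theta_{\tau, \rho}((z - 1) \otimes q)$. By (\ref{eqn:scale}) its
mass is at most $\M(U) + 2 \rho^2 \M(H)$.
\end{proof}

\begin{lem} \label{lem:third}
For every $q \in Q$ the element $(z_{ij} - 1)^3 \otimes q$ is thin.
\end{lem}

\begin{proof}
For each $m \in \{ 1, 2, 3 \}$ we have
\[ z_{ij} = z(e_i + e_{i_m}, e_j + e_{j_m}) \cdot
z(e_i + e_{i_m}, e_{j_m})^{-1} \cdot z(e_{i_m}, e_j + e_{j_m})^{-1} \cdot
z(e_{i_m}, e_{j_m}) . \]
So in the commutative ring $\Z[\Lambda]$, the element $z_{ij} - 1$ belongs to
the ideal generated by the four elements $z(\bu_m, \bv_m) - 1$, where
\[ \bu_m \in \{ e_{i_m}, \, e_i + e_{i_m} \} , \qquad
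\bv_m \in \{ e_{j_m}, \, e_j + e_{j_m} \} . \]
Multiplying these three ideals, we see that it is enough to prove that
\begin{equation} \label{eqn:triple}
\Bigl( \prod\nolimits_{m=1}^3 \bigl( z(\bu_m, \bv_m) - 1 \bigr) \Bigr)
\otimes q
\end{equation}
is thin for each choice of the vectors $\bu_m$ and $\bv_m$.

Put $\bu_0 := e_i$ and $\bv_0 := e_j$. Then $\bu_0, \ldots, \bu_3$ is a basis
of $\Z^I$, and $\bv_0, \ldots, \bv_3$ is a basis of $\Z^J$. Let
$\bu'_0, \ldots, \bu'_3$ and $\bv'_0, \ldots, \bv'_3$ be the dual bases for the
standard inner product. The matrices $\bv'_k (\bu'_l)^\T$ form a basis of $Q$,
so we can assume that $q$ is one of them. Choose $m \in \{ 1, 2, 3 \}$
different from $k$ and $l$. By Lemma \ref{lem:tube} the element
$(z(\bu_m, \bv_m) - 1) \otimes q$ is thin. Hence so is its multiple
(\ref{eqn:triple}).
\end{proof}

\subsection{Exchanging the Scales}

\begin{thm}[Exchange Theorem] \label{thm:exchange}
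For all $\tau, \rho > 0$ there is a horizontal $2$-chain $T(\tau, \rho)$ such
that
\[ \partial T(\tau, \rho) = D(2^{c+1} \tau, \rho) - D(\tau, 2^c \rho)
\quad \text{and} \quad
\M(T(\tau, \rho)) \leq C (\tau \rho + \rho^2) . \]
\end{thm}

\begin{proof}
We treat the six pairs $(i, j)$ separately, in the notation of Subsection
\ref{subsec:tubes}. Write $z := z_{ij}$ and $L := 2^{c(c+1)}$. Then
$\delta_{2^{c+1}}(z) = z^L$. By Lemma \ref{lem:dilY} there is a horizontal
$2$-chain $H$ with
\[ \partial H = \delta_{2^c} Y_{ji} - L \cdot Y_{ji} . \]
Consider the Laurent polynomial
\[ R(y) := y^L - y^{-L} - L \cdot (y - y^{-1}) . \]
The contribution of $(i, j)$ to $D(2^{c+1} \tau, \rho) - D(\tau, 2^c \rho)$ is
$w$ times
\[ \Theta_{\tau, \rho} \bigl( R(z) \otimes e_{ji} \bigr) -
\partial \Bigl( \bigl( \delta_\tau(z) - \delta_\tau(z)^{-1} \bigr) \cdot
\delta_\rho H \Bigr) . \]
The horizontal chain in the second term has mass at most $2 \rho^2 \M(H)$.

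For the first term, note that $R(1) = R'(1) = R''(1) = 0$. So $(y - 1)^3$
divides $R(y)$ in $\Z[y, y^{-1}]$. By Lemma \ref{lem:third} the element
$R(z) \otimes e_{ji}$ is thin. This element does not depend on $\tau$ or
$\rho$, and hence neither does its constant.
\end{proof}


\section{Extremal Cycles} \label{sec:cycles}

\subsection{Assembling the Cycles}

\begin{thm} \label{thm:cycles}
Let $N$ be a positive integer, and put $\rho := 2^{(2c+1) N / (c-1)}$. There is
a $2$-cycle $Z_N$ in $G$ such that
\[ \M(Z_N) \leq C \rho^{c+1} \quad \text{and} \quad
\int_{Z_N} \alpha = 12 c \cdot \rho^{c^2 + c + 1} . \]
The constant $C$ is independent of $N$.
\end{thm}

\begin{proof}
For $0 \leq m \leq N$ define
\[ \tau_m := 2^{-(c+1)(N-m)} \rho^c , \qquad \rho_m := 2^{c (N-m)} \rho . \]
By the choice of $\rho$ we have $\tau_0 = \rho_0$. It follows that
$\rho_m \leq \tau_m$ for all $m$. Also
\[ \tau_m \rho_m = 2^{-(N-m)} \rho^{c+1} . \]
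Using Theorems \ref{thm:core} and \ref{thm:exchange}, define the horizontal
$2$-chain
\[ H_N := \delta_{\rho_0} H_0 + \sum_{m=0}^{N-1} T(\tau_m, \rho_{m+1}) . \]
The first summand has boundary $D(\tau_0, \rho_0)$, and
\[ \partial T(\tau_m, \rho_{m+1}) =
D(\tau_{m+1}, \rho_{m+1}) - D(\tau_m, \rho_m) . \]
Hence $\partial H_N = D(\rho^c, \rho)$. By (\ref{eqn:scale}) and Theorem
\ref{thm:exchange},
\[ \M(H_N) \leq C \sum_{m=0}^{N-1} \tau_m \rho_m \leq C \rho^{c+1} . \]

Now attach the caps from Lemma \ref{lem:cap}:
\[ Z_N := w \cdot \sum_{\substack{1 \leq i, j \leq 3 \\ i \neq j}}
\bigl( \delta_{\rho^c}(z_{ij}) - \delta_{\rho^c}(z_{ij})^{-1} \bigr) \cdot
\Delta_{ji}(\rho) \ - \ H_N . \]
This is a cycle of mass at most $C \rho^{c+1}$. By Proposition
\ref{prop:cartan} the integral of $\alpha$ on $H_N$ is zero. Since
$\delta_{\rho^c}(z_{ij}) = 1 + \rho^{c^2} e_{ij} t^c$, Lemmas \ref{lem:flux}
and \ref{lem:cap} show that each of the six pairs $(i, j)$ contributes
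\[ w \cdot \frac{2c}{w} \cdot
\tr \bigl( \rho^{c^2} e_{ij} \cdot \rho^{c+1} e_{ji} \bigr)
= 2 c \cdot \rho^{c^2 + c + 1} \]
to the integral.
\end{proof}

\begin{proof}[Proof of Theorem \textup{\ref{thm:main}}]
The upper bound is Theorem \ref{thm:upper}. For the lower bound, let $W$ be any
chain with $\partial W = Z_N$. The form $\omega$ is left-invariant, and hence
bounded. By Proposition \ref{prop:cartan} and the Stokes Theorem,
\[ 12 c \cdot \rho^{c^2 + c + 1} = \int_{Z_N} \alpha = \int_W \omega
\leq C \cdot \M(W) . \]
As $N$ varies, the numbers $\rho^{c+1}$ form a geometric progression. So for
every large $v$ there is some $N$ with $\M(Z_N) \leq v \leq C \rho^{c+1}$.
Therefore
\[ v^{(c^2 + c + 1)/(c+1)} \leq C \cdot \FV(Z_N) \leq C \cdot \FV^3_G(v) . \]
The exponent on the left is $c + \frac{1}{c+1}$.
\end{proof}

\begin{rem}
The proof did not use the integrality of $W$. The same lower bound therefore
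holds when the integral cycles $Z_N$ are filled by chains with real
coefficients.
\end{rem}

\subsection{Three Questions}
Our results concern $2$-cycles of unrestricted topological type in Carnot
groups. They do not answer the following questions.

\begin{que}
Does the bound $\FV^3(v) \lesssim v^{c + 1/(c+1)}$ hold for nilpotent Lie groups
of class $c \geq 3$ that are not Carnot?
\end{que}

\begin{que}
What is the optimal exponent for $k$-cycles in Carnot groups of step $c$, when
$k \geq 3$?
\end{que}

Each exchange attaches a new network of tubes, so the construction gives no
bound on the genus of $Z_N$ that is independent of $N$.

\begin{que}
Does the second order Dehn function of $G_c$, which is defined using spheres,
grow more slowly than $\FV^3_{G_c}$?
\end{que}


\end{document}
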